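\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\DeclareMathOperator{\Tree}{Tree}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}
\title[Coupled $\mathcal{PT}$-symmetric oscillators and the $i\phi^3$ field]
{On Coupled $\mathcal{PT}$-Symmetric Oscillators and the Continuum Limit of the $i\phi^3$ Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euclidean scalar field with interaction $i\phi^3$, known as the Yang--Lee model. In dimensions $2$, $3$, $4$ and $5$, and at every strength of the coupling, its lattice correlation functions are shown to have a continuum and infinite volume limit along a subsequence. The limit is not Gaussian and its correlations decay exponentially. For any number of ferromagnetically coupled imaginary cubic oscillators, we also prove that the two lowest levels are real and that the gap between them is at least the harmonic gap. Both results rest on an exact formula for the two-point function in terms of a self-repelling random walk with positive weights.
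\end{abstract}

\maketitle

\section{Introduction}

The objects of this paper are the Hamiltonian
\begin{equation}\label{H}
H=-\tfrac12\Delta+\tfrac12\,q\cdot Bq+i\sum_{j=1}^n\left(\tfrac13 g_jq_j^3+b_jq_j\right)\qquad\text{on }L^2(\R^n)
\end{equation}
and the Euclidean field with formal weight
\begin{equation}\label{field}
\exp\Big(-\int_{\R^d}\big[\tfrac12|\nabla\phi|^2+\tfrac12\phi^2+\tfrac i3\phi^3+ih\phi\big]\,dx\Big).
\end{equation}
Here $g_j>0$, $b_j\ge0$ and $h\in\R$. The matrix $B$ is a \emph{Stieltjes matrix}: it is real, symmetric and positive definite, with nonpositive entries off the diagonal. Thus \eqref{H} includes the cubic field on any finite spatial lattice.

Bessis and Zinn-Justin conjectured that the spectrum of \eqref{H} is real when $n=1$; see \cite{BB}. The oscillator was a test case for \eqref{field}, which Fisher \cite{F} had proposed as the field theory of the Yang--Lee edge singularity below six dimensions. The question behind the conjecture is the following.

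\begin{problem}
Does \eqref{field} define an interacting field theory for $d<6$? Does \eqref{H} have a real vacuum energy and a real mass gap, however large $n$ is?
\end{problem}

The single oscillator is now well understood. Shin \cite{S1} confined its eigenvalues to a sector and found zero-free regions for the eigenfunctions. Reality was proved by Dorey, Dunning and Tateo \cite{DDT} and by Shin \cite{S2}, and finer results are in \cite{EG,GM,R}. All of this work depends on ordinary differential equations. For $n>1$, computations on related cubic oscillators indicate that high levels need not be real \cite{BW}. The field \eqref{field} has been studied by perturbation theory \cite{F,BBJ}, by conformal field theory \cite{C} and by approximate renormalization group equations \cite{KPS}. We know of no rigorous construction of it at arbitrary coupling in any dimension $d\ge2$, nor at any coupling for $d=4$ or $5$. The obstacle is that the weight is complex, so that even its total mass may vanish.

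We proceed in four steps. Section \ref{zero} gives a zero-free region for the lattice partition function and a random walk formula for the two-point function. In Section \ref{trees} we deduce that every truncated correlation has a fixed phase and is bounded by tree diagrams. In Section \ref{levels} we prove that the two lowest levels of \eqref{H} are real, with a gap at least the lowest harmonic frequency (Theorem \ref{spectrum}). Section \ref{limit} contains our principal result, Theorem \ref{main}: for $2\le d\le5$ and every positive value of the renormalized mass, \eqref{field} has a non-Gaussian continuum limit in infinite volume. The limit is taken along a subsequence, and we do not prove that it is unique or rotation invariant. The last section lists these and other remaining questions.

Several earlier ideas enter the proofs. First, Shin \cite{S1}, following Hille \cite{H} and Mezincescu \cite{M}, excludes zeros of an eigenfunction $u$ by integrating the derivative of $u'\bar u$ along a curve. This is Hille's Green's transform. We apply the same device to the partition function, with a random walk in place of the curve. One outcome, Theorem \ref{zerofree}(i), is a Lee--Yang theorem of the kind treated by Lieb and Sokal \cite{LS}. Another, formula \eqref{walk}, is an analogue of an identity of Heilmann and Lieb \cite{HL} for matching polynomials.

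Next, the plan of building a continuum limit from upper and lower diagrammatic bounds is that of Brydges, Fr\"ohlich and Sokal \cite{BFS}, who treated $\phi^4$ in dimensions two and three, also along subsequences. Tree bounds and the triangle diagram go back to Aizenman and Newman \cite{AN}. A pair of such inequalities is used in place of an expansion by Duminil-Copin and Panis \cite{DP}. Alternating signs like those of Theorem \ref{ineq}(i) are classical for repulsive gases \cite{SS}. The use of the exterior square to locate a second eigenvalue is due to Gantmacher and Krein \cite{GK}.

Finally, our limit in four dimensions does not conflict with the triviality of $\phi^4$ \cite{AD}. Its three-point function is imaginary, and reflection positivity is not claimed. In this respect it resembles the negative coupling $\phi^4$ model of Gaw\c edzki and Kupiainen \cite{GaK}.

\section{A zero-free region for the partition function}\label{zero}

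Let $\Lambda$ be a finite set, let $A=(A_{xy})_{x,y\in\Lambda}$ be a Stieltjes matrix, and let $g_x>0$. For $h\in\C^\Lambda$ put
\begin{equation}\label{Z}
Z(h)=\int_{\R^\Lambda}\exp\Big(-\tfrac12\phi\cdot A\phi-i\sum_{x}\big(\tfrac13g_x\phi_x^3+h_x\phi_x\big)\Big)\,d\phi .
\end{equation}
The function $Z$ is entire, and the substitution $\phi\mapsto-\phi$ shows that it is real for real $h$. For each $h$, the function $t\mapsto Z(h+t)$ is a nonzero Schwartz function on $\R^\Lambda$, being the Fourier transform of one. We write $\partial_x=\partial/\partial h_x$, and $u_x=-\partial_xZ/Z$ where $Z\ne0$. Inequalities between vectors are meant componentwise.

The $\phi_x$-derivative of the integrand in \eqref{Z} has integral zero. This gives
\begin{equation}\label{pde}
g_x\partial_x^2Z=\sum_vA_{xv}\partial_vZ+h_xZ,\qquad x\in\Lambda .
\end{equation}

\begin{definition}
Write $A=A^0-J$, where $A^0$ is the diagonal part of $A$. A \emph{path} $\omega$ from $x$ to $y$ is a sequence of sites $x=x_0,x_1,\dots,x_r=y$, with $r\ge0$, together with holding times $t_0,\dots,t_r>0$. We regard it as a step function $\omega(t)$ on $[0,T]$, where $T=\sum t_j$. On the set of these paths we put the positive measure
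$$
dW_{xy}=\prod_{j=1}^rJ_{x_{j-1}x_j}\prod_{j=0}^re^{-A_{x_jx_j}t_j}\,dt_j .
$$
We let $\ell_t\in[0,\infty)^\Lambda$ be the vector whose $v$-component is $g_v$ times the time spent at $v$ during $[0,t]$.
\end{definition}

The symmetric matrix $(A^0)^{-1/2}J(A^0)^{-1/2}$ has nonnegative entries and largest eigenvalue less than $1$. By Perron's theorem its spectral radius is less than $1$. Hence $((A^0)^{-1}J)^r\to0$, and by the Neumann series $W_{xy}$ has total mass $(A^{-1})_{xy}$. In particular, the inverse of a Stieltjes matrix has nonnegative entries. Cutting one holding time in two gives, for $f\ge0$,
\begin{equation}\label{split}
\int\!\!\int_0^Tf\big(\omega|_{[0,t]},\omega|_{[t,T]}\big)\,dt\,dW_{xy}
=\sum_v\iint f(\omega_1,\omega_2)\,dW_{xv}(\omega_1)\,dW_{vy}(\omega_2).
\end{equation}

Here is the form of the Green's transform that we need.

\begin{lemma}\label{green}
Let $f_x$, $x\in\Lambda$, be bounded $C^1$ functions on $[0,\infty)^\Lambda$, and suppose that the functions $r_x=\sum_vA_{xv}f_v-g_x\partial_xf_x$ are bounded. Then
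$$
f_x(0)=\sum_y\int r_y(\ell_T)\,dW_{xy}.
$$
\end{lemma}

\begin{proof}
Let $e_x$ be the unit vector at $x$. Integrating the $s$-derivative of $e^{-A_{xx}s}f_x(t+sg_xe_x)$, we obtain
$$
f_x(t)=\int_0^\infty e^{-A_{xx}s}\Big(r_x+\sum_vJ_{xv}f_v\Big)(t+sg_xe_x)\,ds .
$$
Now iterate. After $k$ steps we have the contribution of the paths with fewer than $k$ jumps. The remainder is at most $\sup|f|\sum_v\big(((A^0)^{-1}J)^k\big)_{xv}$, which tends to zero.
\end{proof}

\begin{theorem}\label{zerofree}\leavevmode
\begin{enumerate}
\item[(i)] If $\Im h_y>0$ for all $y$, then $Z(h)\neq0$ and $\Im u_x(h)>0$ for all $x$.
\item[(ii)] If $h\ge0$, then $Z(h)\ne0$ and $u_x(h)>0$ for all $x$.
\item[(iii)] For every real $h$,
\begin{equation}\label{walk}
(\partial_xZ\,\partial_yZ-Z\,\partial_x\partial_yZ)(h)=\int Z(h+\ell_T)^2\,dW_{xy}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Lemma \ref{green} three times, with $Z$ and its derivatives evaluated at $h+t$. Equation \eqref{pde} gives the pairs
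\begin{align*}
f_x&=-\Im(\bar Z\,\partial_xZ), & r_x&=(\Im h_x)\,|Z|^2 &&\text{in case (i)},\\
f_x&=-Z\,\partial_xZ, & r_x&=g_x(\partial_xZ)^2+(h_x+t_x)Z^2 &&\text{in case (ii)}.
\end{align*}
In both cases $r_x\ge0$ on the orthant, and $r_x>0$ almost everywhere. We may assume that the graph defined by $J$ is connected, since otherwise $Z$ is a product over its components. The paths that visit every site then have positive measure, and on them $\ell_T$ has an absolutely continuous distribution. Hence $f_x(0)>0$, which proves (i) and (ii).

For (iii), fix $y$ and take $f_x=\partial_xZ\,\partial_yZ-Z\,\partial_x\partial_yZ$. By \eqref{pde} and its $h_y$-derivative,
$$
g_x\partial_xf_x=g_x\partial_x^2Z\,\partial_yZ-Z\,\partial_y(g_x\partial_x^2Z)=\sum_vA_{xv}f_v-\delta_{xy}Z^2 .
$$
So $r_x=\delta_{xy}Z^2$, and \eqref{walk} follows.
\end{proof}

\begin{remark}
On a single site $Z$ is an exponential times an Airy function, and \eqref{walk} reduces to the classical formula ${\rm Ai}'(h)^2-h\,{\rm Ai}(h)^2=\int_h^\infty{\rm Ai}^2$.
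\end{remark}

\section{The correlations are bounded by trees}\label{trees}

\begin{definition}
Let $\Omega$ be the set of $h\in\R^\Lambda$ such that $Z(h+t)\ne0$ for all $t\ge0$. Put $F=-\log|Z|$. For $h\in\Omega$ and $k\ge2$ define
$$
U(x_1,\dots,x_k;h)=(-1)^k\partial_{x_1}\cdots\partial_{x_k}F(h),\qquad G_{xy}(h)=U(x,y;h).
$$
We often omit $h$. Let $\Tree(x_1,\dots,x_k)$ be the following sum over all trees with leaves labelled $1,\dots,k$ and with $k-2$ inner vertices of degree three. Leaf $j$ is placed at $x_j$, each inner vertex is summed over $v\in\Lambda$ with weight $2g_v$, and each edge contributes a factor $G$. Thus $\Tree(x,y)=G_{xy}$ and $\Tree(x,y,z)=2\sum_vg_vG_{xv}G_{yv}G_{zv}$.
\end{definition}

By Theorem \ref{zerofree}(ii), $\Omega$ contains every $h\ge0$. The truncated correlations of the normalized weight in \eqref{Z} are
$$
\langle\phi_{x_1};\dots;\phi_{x_k}\rangle=(-i)^{k-2}\,U(x_1,\dots,x_k).
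$$

\begin{theorem}\label{ineq}
Let $h\in\Omega$ and $k\ge2$.
\begin{enumerate}
\item[(i)] $U(x_1,\dots,x_k;h)\ge U(x_1,\dots,x_k;h+t)\ge0$ for all $t\ge0$.
\item[(ii)] $U(x_1,\dots,x_k)\le\Tree(x_1,\dots,x_k)$.
\item[(iii)] The three-point function satisfies
$$
U(x,y,z)\ge\Tree(x,y,z)-8\sum_{v,v',v''}g_vg_{v'}g_{v''}\,G_{xv'}G_{yv''}G_{zv}\,G_{vv'}G_{v'v''}G_{v''v}.
$$
\item[(iv)] If $h\ge0$, then $G_{xy}\le(A^{-1})_{xy}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $w_h(t)=\exp\big(-2F(h+t)+2F(h)\big)$. Then \eqref{walk} reads
\begin{equation}\label{Gw}
G_{xy}(h)=\int w_h(\ell_T)\,dW_{xy}.
\end{equation}
If $h\ge0$, then $\partial_xF=u_x>0$, so $w_h\le1$. This proves (iv).

We may differentiate \eqref{Gw} under the integral, because $W_{xy}$ is finite and all derivatives of $Z$ are bounded on $\R^\Lambda$. For a nonempty list $S$ of sites, let $\partial_S$ be the corresponding derivative. Integration along $t\mapsto h+\ell_t$ gives
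\begin{equation}\label{along}
\partial_SF(h+\ell_T)-\partial_SF(h)=(-1)^{|S|+1}\int_0^Tg_{\omega(t)}\,U(\omega(t),S;h+\ell_t)\,dt .
\end{equation}
Hence the chain rule yields
\begin{equation}\label{rec}
U(x,y,S;h)=\sum_{\{S_1,\dots,S_r\}}\int w_h(\ell_T)\prod_{j=1}^r\Big(\int_0^T2g_{\omega(t)}\,U(\omega(t),S_j;h+\ell_t)\,dt\Big)dW_{xy}.
\end{equation}
The sum is over the partitions of the entries of $S$ into nonempty sublists.

\smallskip\noindent\emph{Part (i).} Each $U$ on the right of \eqref{rec} has fewer arguments than the one on the left, and $h+\ell_t\in\Omega$. By induction, starting from \eqref{Gw}, all the functions $U$ are nonnegative on $\Omega$. They are nonincreasing because $\partial_zU(S)=-U(S,z)$.

\smallskip\noindent\emph{Part (ii).} Since $G\ge0$, the difference $F(h+t')-F(h)$ is nondecreasing in $h$ for $t'\ge0$. So the walk repels itself, in the sense that
$$
w_h(t+t')=w_h(t)\,w_{h+t}(t')\le w_h(t)\,w_h(t')\qquad(t,t'\ge0).
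$$
With \eqref{split} and \eqref{Gw} this shows that, for nonnegative functions $f_j$ on $\Lambda$,
\begin{equation}\label{cut}
\int w_h(\ell_T)\!\!\int\limits_{0<t_1<\dots<t_r<T}\!\!\prod_{j}f_j(\omega(t_j))\,dt\;dW_{xy}
\le\sum_{v_1,\dots,v_r}G_{xv_1}G_{v_1v_2}\cdots G_{v_ry}\prod_jf_j(v_j).
\end{equation}
In \eqref{rec}, bound $U(\,\cdot\,;h+\ell_t)$ by $U(\,\cdot\,;h)$, order the $r$ times, and use \eqref{cut}. We get
$$
U(x,y,S)\le\sum_{(S_1,\dots,S_r)}\ \sum_{v_1,\dots,v_r}G_{xv_1}G_{v_1v_2}\cdots G_{v_ry}\prod_{j=1}^r2g_{v_j}U(v_j,S_j),
$$
where the partitions are now ordered. The functions $\Tree$ satisfy the same relation with equality, as one sees by following the path in the tree from leaf $x$ to leaf $y$. So (ii) follows by induction.

\smallskip\noindent\emph{Part (iii).} Take $S=(z)$ in \eqref{rec}, and cut the path at time $t$. By \eqref{split}, the equality $w_h(t+t')=w_h(t)w_{h+t}(t')$ and \eqref{Gw},
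$$
U(x,y,z;h)=2\sum_vg_v\int w_h(\ell_T)\,G_{vy}(h+\ell_T)\,G_{vz}(h+\ell_T)\,dW_{xv}.
$$
Replacing $h+\ell_T$ by $h$ in the two factors $G$ would give $\Tree(x,y,z)$. Put
$$
d_{vy}=\int w_h(\ell_T)\big(G_{vy}(h)-G_{vy}(h+\ell_T)\big)\,dW_{xv}.
$$
Then (i) gives $\Tree(x,y,z)-U(x,y,z)\le2\sum_vg_v(d_{vy}G_{vz}+d_{vz}G_{vy})$. By \eqref{along}, (i), \eqref{cut} and (ii),
$$
d_{vy}\le\sum_{v'}g_{v'}G_{xv'}G_{v'v}\,U(v',v,y)\le2\sum_{v',v''}g_{v'}g_{v''}G_{xv'}G_{v'v}G_{v'v''}G_{vv''}G_{yv''}.
$$
The triple sum in (iii) is symmetric in $y$ and $z$, so the two terms together give the factor $8$.
\end{proof}

The continuum limit requires negative values of $h$. The next lemma shows that, for constant $h$, Theorem \ref{ineq} holds all the way down to the largest zero of $Z$. Let $\one=(1,\dots,1)$.

\begin{lemma}\label{pick}
For $t\in\R^\Lambda$, the zeros $s_j$ of $z(s)=Z(t+s\one)$ are real. Counting them with multiplicity, we have
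\begin{equation}\label{nev}
-(z'/z)'(s)=c+\sum_j(s-s_j)^{-2}
\end{equation}
with a constant $c\ge0$. If $Z(s\one)\ne0$ for all $s\ge s_*$, then $s_*\one\in\Omega$.
\end{lemma}

\begin{proof}
By Theorem \ref{zerofree}(i), the real entire function $z$ has only real zeros, and $-z'/z=\sum_xu_x$ maps the upper half-plane into itself. Differentiating its Nevanlinna representation gives \eqref{nev}.

For the last assertion we may assume $s_*<0$. Choose $\delta>0$ so that $\sum_{x,y}\partial_x\partial_yF(s\one)\le\delta^{-2}$ on $[s_*,0]$. Suppose that $s\in[s_*,0]$ and $s\one\in\Omega$, and let $t\ge0$. The corresponding function $z$ has no zeros in $[s,\infty)$. By \eqref{nev} and Theorem \ref{ineq}(i), each of its zeros satisfies
$$
(s-s_j)^{-2}\le\sum_{x,y}G_{xy}(s\one+t)\le\sum_{x,y}G_{xy}(s\one)\le\delta^{-2}.
$$
As $t\geq 0$ was arbitrary, $s'\one\in\Omega$ for all $s'>s-\delta$. Starting from $s=0$, we reach $s_*$ in finitely many steps.
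\end{proof}

\section{The two lowest levels are real}\label{levels}

Let $V$ be the potential in \eqref{H}. Put $R=\sqrt B$, and let $\nu>0$ be the smallest eigenvalue of $R$. Then $\nu$ is the gap of the harmonic part $H_0=-\frac12\Delta+\frac12q\cdot Bq$.

We use the following standard facts \cite{RS,Si,EN}. Since $\Re V\ge0$, Kato's inequality shows that the closure of $H$ on $C_c^\infty$ is m-accretive. The semigroup $e^{-tH}$ is given by the Feynman--Kac formula, so its kernel is bounded in modulus by that of $e^{-tH_0}$. Hence $e^{-tH}$ is Hilbert--Schmidt for all $t>0$, and therefore of trace class. The spectrum of $H$ consists of eigenvalues $\lambda_j$, which we repeat according to algebraic multiplicity. Only finitely many lie in any left half-plane, and all have $\Re\lambda_j\ge\frac12\tr R$. The nonzero eigenvalues of $e^{-tH}$ are the numbers $e^{-t\lambda_j}$, and by Lidskii's theorem their sum is $\tr e^{-tH}$. The spectrum is symmetric about the real axis, because $H$ commutes with $\mathcal{PT}:f(q)\mapsto\overline{f(-q)}$.

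\begin{theorem}\label{spectrum}
The operator \eqref{H} has infinitely many eigenvalues. They can be numbered so that $\lambda_0$ and $\lambda_1$ are real and
$$
0<\lambda_0<\lambda_0+\nu\le\lambda_1\le\Re\lambda_2\le\Re\lambda_3\le\cdots .
$$
In particular $\lambda_0$ is algebraically simple.
\end{theorem}

No smallness of the $g_j$ is assumed, and the bound on the gap does not deteriorate with $n$.

\begin{proof}
\emph{Step 1: there are infinitely many eigenvalues.} Let $\xi$ be a Brownian bridge in $\R^n$ of duration $t$, with its time average subtracted. By the Feynman--Kac formula and a translation of $q$,
$$
\tr e^{-tH}=(2\pi t)^{-n/2}\,\mathbb E\int\exp\Big(-\int_0^tV(q+\xi)\,ds\Big)dq .
$$
Since $\int_0^t\xi\,ds=0$, we have
$$
\int_0^tV(q+\xi)\,ds=tV(q)+i\sum_jg_jq_j\int_0^t\xi_j^2\,ds+\int_0^tV(\xi)\,ds .
$$
Put $q=t^{-1/3}y$. The coefficient of $iy_j$ becomes $t^{2/3}b_j+t^{-1/3}g_j\int_0^t\xi_j^2\,ds$. It is nonnegative and tends to zero in probability as $t\to0$. Move each $y_j$ to the line $\R-i$. For $t\le1$ the integrand is then bounded by a constant times $\exp(-\sum g_j(\Re y_j)^2)$. By dominated convergence,
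$$
t^{5n/6}\tr e^{-tH}\longrightarrow(2\pi)^{-n/2}\prod_j2\pi g_j^{-1/3}{\rm Ai}(0)>0\qquad(t\to0).
$$
So $\sum e^{-t\lambda_j}$ is unbounded as $t\to0$, and the sum is infinite. We number the $\lambda_j$ by nondecreasing real part.

\smallskip\noindent\emph{Step 2: an inequality for determinants.} Let $\psi$ be the normalized ground state of $H_0$, and let $\psi_p=e^{-ip\cdot q}\psi$. Define
$$
K_t(p,p')=\int\psi_p\,e^{-tH}\psi_{p'}\,dq=e^{-t\tr R/2}\,\mathbb E\exp\Big(-ip\cdot X_0-ip'\cdot X_t-i\int_0^t\Im V(X_s)\,ds\Big).
$$
Here $X$ is the stationary Gaussian process with covariance $\frac12R^{-1}e^{-|s|R}$. We claim that if $p_1\ge p_2\ge0$ and $p_1'\ge p_2'\ge0$, then
\begin{equation}\label{det}
0\le-\det\big(K_t(p_k,p_l')\big)_{k,l=1}^2\le\frac{|p_1-p_2|\,|p_1'-p_2'|}{2\nu}\,e^{-\nu t}\,K_t(0,0)^2 .
\end{equation}

By bounded convergence, it suffices to prove \eqref{det} with the time integral replaced by $\epsilon$ times the sum over $s=0,\epsilon,\dots,t$, where $t/\epsilon$ is an integer. Let $A$ be the inverse covariance matrix of $(X_0,X_\epsilon,\dots,X_t)$. By Mehler's formula it is block tridiagonal. Its diagonal blocks are $2R\coth\epsilon R$, except for $R\coth\epsilon R+R$ at the two ends, and the adjacent blocks are $-R/\sinh\epsilon R$. With $c_l=\pi^2l^2/\epsilon^2$,
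$$
\epsilon R\coth\epsilon R=1+2\sum_{l\ge1}\big(1-c_l(B+c_l)^{-1}\big),\qquad
\frac{\epsilon R}{\sinh\epsilon R}=\prod_{l\ge1}c_l(B+c_l)^{-1}.
$$
The entries of $(B+c_l)^{-1}$ are nonnegative, and $R=\lim_{\epsilon\to\infty}R\coth\epsilon R$. Hence $A$ is a Stieltjes matrix.

The discretized $K_t(p,p')$ is therefore a positive constant times a function $Z(h)$ as in \eqref{Z}. The couplings are $\epsilon g_j$. The fields are $\epsilon b_j$, with $p$ added at time $0$ and $p'$ added at time $t$. So $h\ge0$, and by Theorem \ref{zerofree}(ii) the numbers $K_{kl}=K_t(p_k,p_l')$ have one sign and satisfy $0<|K_{kl}|\le|K_t(0,0)|$.

Define $\Gamma$ by $K_{11}K_{22}=e^{-\Gamma}K_{12}K_{21}$. It is a mixed second difference of $F$. So it is an average of $(p_1-p_2)\cdot G\,(p_1'-p_2')$, where $G$ denotes the block between times $0$ and $t$. By Theorem \ref{ineq}(i) and (iv),
$$
0\le\Gamma\le\tfrac12(p_1-p_2)\cdot R^{-1}e^{-tR}(p_1'-p_2').
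$$
Since $-\det(K_{kl})=K_{12}K_{21}(1-e^{-\Gamma})$, this proves \eqref{det}.

\smallskip\noindent\emph{Step 3: the exterior square.} Fix $t>0$ so small that $t|\Im\lambda_j|<2\pi$ whenever $\Re\lambda_j\le\Re\lambda_1$. The operator $Q=e^{-tH}\wedge e^{-tH}$ on antisymmetric functions of $(q,q')$ is compact. Its nonzero eigenvalues are the numbers $e^{-t(\lambda_j+\lambda_k)}$ with $j<k$.

The vectors $\psi_{p_1}\wedge\psi_{p_2}$ with $p_1\ge p_2\ge0$ span a dense subspace. Indeed, if an antisymmetric $f$ is orthogonal to all of them, then the Fourier transform of $\bar f\,(\psi\otimes\psi)$ is entire and vanishes on an open subset of $\R^{2n}$, so $f=0$. Their complex conjugates also span a dense subspace. Now
$$
\sum_{r\ge1}\zeta^r\det\big(K_{rt}(p_k,p_l')\big)
$$
is a matrix element of $(1-\zeta Q)^{-1}-1$ between such vectors. It extends to a meromorphic function of $\zeta$, whose poles are reciprocals of eigenvalues of $Q$. By density we can choose the vectors so that $e^{t(\lambda_0+\lambda_1)}$ is a pole. The radius of convergence is then $\varrho=e^{t\Re(\lambda_0+\lambda_1)}$.

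The spectral radius formula gives $\limsup_r|K_{rt}(0,0)|^{1/r}\le e^{-t\Re\lambda_0}$. So \eqref{det} implies $\varrho\ge e^{t(2\Re\lambda_0+\nu)}$, that is, $\Re\lambda_1\ge\Re\lambda_0+\nu$. Hence $\lambda_0$ is simple, and it is real because $\bar\lambda_0$ is also an eigenvalue.

By \eqref{det} the coefficients of the series are nonpositive. Pringsheim's theorem then shows that the positive number $\varrho$ is itself a pole. Thus $\varrho=e^{t(\lambda_0+\lambda_k)}$ for some $k$ with $\Re\lambda_k=\Re\lambda_1$. By the choice of $t$ this $\lambda_k$ is real, and we rename it $\lambda_1$.
\end{proof}

\section{The continuum limit below six dimensions}\label{limit}

Throughout this section $2\le d\le5$ and $\alpha=1-d/6$. The letter $C$ denotes constants that depend only on $d$.

Let $0<a\le1\le L$, where $L/a\ge3$ is an integer, and let $\T=(a\Z/L\Z)^d$. We represent points of $\T$ in $(-L/2,L/2]^d$. Integrals, convolutions, $L^p$ norms and Fourier transforms on $\T$ refer to the measure $\int=a^d\sum_x$, and $\delta$ is the unit for convolution. The lattice Laplacian $\Delta_a$ has symbol $-D(p)$, where
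$$
D(p)=2a^{-2}\sum_j(1-\cos ap_j)\ge\frac4{\pi^2}|p|^2,\qquad p\in\tfrac{2\pi}L\Z^d\cap\big(-\tfrac\pi a,\tfrac\pi a\big]^d .
$$
The free propagator is $P_m=(m-\Delta_a)^{-1}\delta$.

The lattice version of \eqref{field} is \eqref{Z} with $\Lambda=\T$, $A=a^d(1-\Delta_a)$, $g_x=a^d$ and $h_x=a^dh$. From now on $h$ is a real number. We write
$$
G(x)=G_{0x},\qquad\chi=\int G,\qquad m=1/\chi .
$$
So $\chi$ is the susceptibility and $m$ is the square of the renormalized mass.

\begin{remark}
Nothing is lost by fixing the other coefficients in \eqref{field}. The cubic coupling can be made equal to $1$ by a change of scale, because $d\neq 6$. A translation $\phi\mapsto\phi+ic$ changes the bare mass and $h$, but not the truncated correlations. The dimensionless coupling is $m^{-3\alpha}$, so large $m$ means weak coupling.
\end{remark}

\begin{lemma}\label{edge}
On each torus, $Z$ has a largest real zero $h_c<0$ as a function of $h$. For $h>h_c$, Theorem \ref{ineq} applies and
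\begin{equation}\label{chi}
\chi(h)=L^{-d}\sum_j(h-h_j)^{-2},
\end{equation}
where the $h_j\le h_c$ are the zeros of $Z$. Thus $m$ increases from $0$ to $\infty$ on $(h_c,\infty)$, with positive derivative. On a fixed torus, $G=P_m+O(m^{-4})$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Dividing \eqref{pde} by $Z$ gives $\sum_vA_{xv}u_v+g_xu_x^2=h_x+g_xG_{xx}$. We evaluate this identity and its derivative in the field at site $0$ at a constant field $h\ge0$, where $u_x=u>0$. With $M=1+2u$ and $\Theta(x)=U(x,x,0)\ge0$, the result is
$$
u+u^2=h+G(0),\qquad(M-\Delta_a)G=\delta-\Theta .
$$
The first equation shows that $M\to\infty$ as $h\to\infty$. Integrating the second gives $\chi\le1/M$. Since $G\le a^{-d}\chi$, Theorem \ref{ineq}(ii) gives $\int\Theta\le2\chi\int G^2\le2a^{-d}M^{-3}$. Hence $G=P_M+O(M^{-4})$ and $m=M+O(M^{-2})$, so that $G=P_m+O(m^{-4})$.

Now $L^d\chi=-(Z'/Z)'$, the primes denoting derivatives in $h$. Since $\chi\to0$ as $h\to\infty$, the constant in \eqref{nev} vanishes. Since $\chi>0$, there is at least one zero, and by Theorem \ref{zerofree}(ii) all zeros are negative. The rest follows from Lemma \ref{pick}.
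\end{proof}

The only renormalization we make is to measure $h$ from $h_c=h_c(a,L)$. For $\eta>0$ we regard $U(0,x_2,\dots,x_k;h_c+\eta)$ as a function on $(\R^d)^{k-1}$. It is taken to be constant on products of cubes $x_j+[0,a)^d$, $x_j\in\T$, and zero elsewhere. We can now state the principal theorem.

\begin{theorem}\label{main}
Let $2\le d\le5$. Every sequence of tori with $a\to0$ and $L\to\infty$ has a subsequence along which, for all $k\ge2$ and all $\eta>0$, the functions $U(0,x_2,\dots,x_k;h_c+\eta)$ converge weakly in $L^1((\R^d)^{k-1})$. The limits $U_k^\eta$ are nonnegative, belong to $L^{3/2}$, and have the following properties.
\begin{enumerate}
\item[(i)] For each $\eta$ there are $\kappa>0$ and $C_\eta$ such that $\int e^{\kappa\max_j|x_j|}\,U_k^\eta\le k!\,C_\eta^k$ for all $k$.
\item[(ii)] No $U_k^\eta$ vanishes identically. In particular the limit is not Gaussian.
\item[(iii)] The susceptibility $\chi=\int U_2^\eta$ is continuous in $\eta$, and
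\begin{equation}\label{chibound}
\tfrac12\eta^{-1/2}\le\chi\le C(\eta^{-1/2}+\eta^{-2}).
\end{equation}
So $m=1/\chi$ takes every positive value.
\item[(iv)] For large $\eta$ the limit agrees with lowest order perturbation theory:
\begin{gather*}
\sup_p\Big|\widehat{U_2^\eta}(p)-\frac1{|p|^2+m}\Big|\le Cm^{-1-3\alpha/2},\\
\Big\|U_3^\eta(x,y)-2\int U_2^\eta(v)\,U_2^\eta(x-v)\,U_2^\eta(y-v)\,dv\Big\|_1\le Cm^{-3-3\alpha}.
\end{gather*}
\end{enumerate}
\end{theorem}

The truncated Schwinger functions of the limit are the translation invariant functions $(-i)^{k-2}U_k^\eta(x_2-x_1,\dots,x_k-x_1)$. The leading terms in (iv) have sizes $m^{-1}$ and $2m^{-3}$, so the relative errors tend to zero with the coupling. The point $\eta=0$, where $\chi$ diverges, is the Yang--Lee edge.

To prove the theorem we follow $G$ as $h$ decreases from $+\infty$. We have
\begin{equation}\label{dh}
-\partial_hU(x_1,\dots,x_k)=\int U(x_1,\dots,x_k,z)\,dz .
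\end{equation}
Define an even function $E$ on $\T$ and a number $\theta$ by
\begin{equation}\label{flowh}
-\partial_hG=2\chi\,(G*G-E),\qquad\theta=m^2\int E .
\end{equation}
Put $N=\|G\|_{3/2}$. Theorem \ref{ineq}(i)--(iii) and Young's inequality give
\begin{equation}\label{E}
0\le E\le G*G,\qquad0\le\theta\le4\,(G*G*G)(0)\le4N^3 .
\end{equation}
Integrating \eqref{flowh} over $\T$, and then taking $m$ as the variable, we find
\begin{equation}\label{flowm}
-\partial_h\chi=2\chi^3(1-\theta),\qquad-\partial_mG=\frac{G*G-E}{1-\theta}\ge0 .
\end{equation}
The bare mass does not appear in these relations. This is why its divergence for $d\geq4$ causes no difficulty. The next lemma gives bounds that are uniform in the lattice spacing.

\begin{lemma}\label{weak}
There is $m_*\ge1$, depending only on $d$, such that on every torus and for all $m\ge m_*$,
\begin{enumerate}
\item[(a)] $N\le Cm^{-\alpha}$ and $\theta\le\min(\frac12,Cm^{-3\alpha})$;
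\item[(b)] $\int(\cosh\kappa x^1-1)\,G\le4\kappa^2m^{-2}$ whenever $0<\kappa\le\min(\sqrt{m/10},1/a)$, where $x^1$ is the first coordinate of $x$;
\item[(c)] $|\hat G(p)-\hat P_m(p)|\le Cm^{-1-3\alpha/2}$ for all $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The heat kernel $e^{t\Delta_a}\delta$ is nonnegative and has integral $1$. It is at most $L^{-d}\sum_pe^{-tD(p)}\le C(t^{-d/2}+1)$. So its $L^{3/2}$ norm is at most $C(t^{-d/6}+1)$. We integrate against $e^{-mt}dt$ and use $d<6$ to get
\begin{equation}\label{free}
\|P_m\|_{3/2}\le c_0m^{-\alpha}\qquad(m\ge1),
\end{equation}
where $c_0$ depends only on $d$. Put $c_1=4c_0/\alpha$ and $\beta=3\alpha/2$.

Suppose that, for some $m_1\ge m_*$,
\begin{equation}\label{boot}
N\le2c_1m^{-\alpha}\qquad\text{for all }m\ge m_1 .
\end{equation}
This holds when $m_1$ is large enough, depending on the torus, because $G\le a^{-d}\chi$ implies $N\le a^{-d/3}m^{-1}$. We shall show that \eqref{boot} implies (a), (b), (c) and the better bound $N\le c_1m^{-\alpha}$ for all $m\ge m_1$. By continuity \eqref{boot} then holds with $m_1=m_*$, and the lemma follows. The constants $C$ below do not depend on $m_*$, which is taken large in terms of them.

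By \eqref{E} and \eqref{boot}, $\theta\le Cm^{-3\alpha}\le\frac12$. This is (a). If $a^2m\ge1$, we also use $\theta\le4a^{-d}m^{-3}$, which gives $a^2m\theta\le4a^{2-d}m^{-2}\le4m^{-3\alpha}$. So in all cases
\begin{equation}\label{theta}
(1+a^2m)\,\theta\le Cm^{-3\alpha}.
\end{equation}

\smallskip\noindent\emph{Proof of (b).} Let $\gamma(x)=\cosh\kappa x^1$ and $Y=\int(\gamma-1)G>0$. On the torus $\gamma(x+y)+\gamma(x-y)\le2\gamma(x)\gamma(y)$, and $G$ is even. Hence
\begin{equation}\label{cosh}
\int(\gamma-1)\,G*G\le(\chi+Y)^2-\chi^2=2\chi Y+Y^2 .
\end{equation}
By \eqref{flowm}, the function $y=m^2Y$ therefore satisfies
$$
-\partial_my\le\frac{2\theta}{1-\theta}\,\frac ym+\frac{y^2}{(1-\theta)m^2}\le\frac{4\theta y}m+\frac{2y^2}{m^2}.
$$
Let $I(m)=\exp\int_m^\infty4\theta(s)\,ds/s$. Then $1\le I\le2$ if $m_*$ is large, and $\partial_m(I/y)\le4/m^2$. By Lemma \ref{edge}, $G=m^{-1}\delta+m^{-2}\Delta_a\delta+O(m^{-3})$ as $m\to\infty$. Since $\kappa a\le1$, it follows that
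$$
y(\infty)=2a^{-2}(\cosh\kappa a-1)\le\tfrac{10}9\kappa^2 .
$$
Thus $I/y\ge\frac9{10}\kappa^{-2}-4/m\ge\frac12\kappa^{-2}$, and so $y\le4\kappa^2$.

\smallskip\noindent\emph{Proof of (c).} Take $\kappa^2=m/(10+10a^2m)$. By (b), the right side of \eqref{cosh} is at most $10\kappa^2m^{-3}$. The same holds for each coordinate, and $\cosh s-1\ge s^2/2+s^4/24$. Hence
$$
\int|x|^2\,G*G\le Cm^{-3},\qquad\int|x|^4\,G*G\le C(1+a^2m)\,m^{-4}.
$$
By the Cauchy--Schwarz inequality, \eqref{E} and \eqref{theta},
$$
\int|x|^2E\le\Big(\theta m^{-2}\int|x|^4\,G*G\Big)^{1/2}\le Cm^{-3-\beta}.
$$
We rewrite \eqref{flowm} as
$$
-\partial_mG=G*G+\Phi,\qquad\Phi=\frac{\theta\,G*G-E}{1-\theta}.
$$
The function $\Phi$ is even and has integral zero. Moreover $\int|\Phi|\le Cm^{-2-\beta}$ and $\int|x|^2|\Phi|\le Cm^{-3-\beta}$. Therefore, writing $D=D(p)$,
$$
|\hat\Phi(p)|\le\int(1-\cos p\cdot x)\,|\Phi|\le Cm^{-2-\beta}\min(1,D/m)\le Cm^{-2-\beta}\frac D{m+D}.
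$$
The difference $\rho=\hat G(p)-\hat P_m(p)$ satisfies $-\partial_m\rho=(\hat G+\hat P_m)\rho+\hat\Phi$. Since $G\geq0$, we have $|\hat G+\hat P_m|\le\frac1m+\frac1{m+D}$. So for almost every $m$,
$$
-\partial_m\big(m(m+D)|\rho|\big)\le m(m+D)\,|\hat\Phi|\le CDm^{-1-\beta}.
$$
By Lemma \ref{edge}, $m(m+D)\rho\to0$ as $m\to\infty$. Integrating from $m$ to $\infty$, we get $m(m+D)|\rho|\le CDm^{-\beta}$. This implies (c).

\smallskip\noindent\emph{Improvement of \eqref{boot}.} Convolution with $G-P_m$ has norm at most $2/m$ on $L^1$. By (c), its norm on $L^2$ is at most $Cm^{-1-\beta}$. By the Riesz--Thorin theorem, its norm on $L^{3/2}$ is at most $Cm^{-1-2\beta/3}=Cm^{-1-\alpha}$. Using \eqref{free} and \eqref{boot}, we obtain
$$
\|G*G\|_{3/2}\le\chi\|P_m\|_{3/2}+Cm^{-1-\alpha}N\le\big(c_0+Cm^{-\alpha}\big)m^{-1-\alpha}\le2c_0m^{-1-\alpha},
$$
provided $m_*$ is large. Finally $0\le-\partial_mG\le2\,G*G$, and $G\to0$ as $m\to\infty$. Hence
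$$
N\le\int_m^\infty4c_0s^{-1-\alpha}\,ds=c_1m^{-\alpha}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first work on an arbitrary torus, with $h=h_c+\eta$. Let $\eta_*$ be the value of $\eta$ at which $m=m_*$.

\smallskip\noindent\emph{Step 1: the susceptibility.} By \eqref{flowm}, $\partial_h(m^2)=4(1-\theta)\le4$. Since $m\to0$ as $\eta\to0$, we get $m^2\le4\eta$. This is the lower bound in \eqref{chibound}.

Formula \eqref{chi} shows that $-\partial_h\chi\le2\chi/\eta$. For $\eta\ge\eta_*$ we also have $-\partial_h\chi\ge\chi^3$, because $\theta\le\frac12$. Hence $\chi^2\le2/\eta$ for $\eta\ge\eta_*$, and in particular
$$
\eta_*\le2m_*^2 .
$$
By \eqref{chi} again, $\eta^2\chi$ is nondecreasing. So $\chi\le\eta_*^2m_*^{-1}\eta^{-2}\le4m_*^3\eta^{-2}$ for $\eta\le\eta_*$. Thus \eqref{chibound} holds on every torus.

\smallskip\noindent\emph{Step 2: the two-point function.} We claim that for each $\eta>0$ there are $\kappa>0$ and $C_\eta$, independent of the torus, such that
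\begin{equation}\label{unif}
\|G\|_{3/2}\le C_\eta,\qquad\int e^{\kappa|x|}G\le C_\eta .
\end{equation}
For $\eta\ge\eta_*$ this follows from Lemma \ref{weak} at $m=m_*$, since $G$ is nonincreasing in $h$.

Suppose $\eta<\eta_*$. On $[\eta,\eta_*]$ we have $\chi\le X=4m_*^3\eta^{-2}$, and so $0\le-\partial_hG\le2X\,G*G$. With $Y$ as in \eqref{cosh}, it follows that
$$
-\partial_hN\le2X^2N,\qquad-\partial_hY\le2X(2X+Y)Y .
$$
The interval has length at most $2m_*^2$, so Gronwall's inequality bounds $N$. At $\eta_*$ we have $Y\le4\kappa^2$ if $\kappa^2\le\frac1{10}$. Choose $\kappa$ so that also $4\kappa^2\exp\big(4m_*^2X(2X+1)\big)<1$. Then $Y<1$ on the whole interval. The same holds for each coordinate, so \eqref{unif} follows after we replace $\kappa$ by $\kappa/\sqrt d$.

\smallskip\noindent\emph{Step 3: the higher correlations.} The sum $\Tree(0,x_2,\dots,x_k)$ has at most $2^kk!$ terms, each with $2k-3$ edges. The distance $\max|x_j|$ is at most the sum of the lengths of the edges. So Theorem \ref{ineq}(ii) and \eqref{unif} give the bound in (i) on every torus, with a larger $C_\eta$. By Minkowski's inequality, applied to the integration over the inner vertices, each term has $L^{3/2}$ norm at most $2^{k-2}N^{k-1}\chi^{k-2}$.

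For a lower bound, put $\mu_k=L^{-d}\sum_j(h-h_j)^{-k}$. By \eqref{dh} and \eqref{chi},
$$
\int U(0,x_2,\dots,x_k)\,dx_2\cdots dx_k=(-\partial_h)^{k-2}\chi=(k-1)!\,\mu_k .
$$
Now $2\mu_3=-\partial_h\chi$ is nonincreasing in $h$, and it is at least $\chi^3$ for $\eta\ge\eta_*$. So $2\mu_3\ge\min(\chi^3,m_*^{-3})$ for all $\eta$. Jensen's inequality gives $\mu_k\ge\mu_2(\mu_3/\mu_2)^{k-2}$, where $\mu_2=\chi$. In view of \eqref{chibound}, $\mu_k$ has a positive lower bound that depends only on $d$, $k$ and $\eta$.

\smallskip\noindent\emph{Step 4: passage to the limit.} For fixed $k$ and $\eta$, our step functions are bounded in $L^{3/2}$ and have a uniformly bounded exponential moment. So they form a relatively weakly compact subset of $L^1$. By a diagonal argument, we choose a subsequence along which they converge for all $k$ and all rational $\eta$.

By \eqref{dh}, Step 3 and monotonicity in $h$, they are Lipschitz in $\eta$ in the $L^1$ norm on each half-line $[\eta_0,\infty)$ with $\eta_0>0$, uniformly in the torus. Hence they converge weakly for all $\eta>0$, and the limits are continuous in $\eta$. Weak convergence preserves nonnegativity, the upper bounds and the total integrals. This proves (i), (ii) and (iii).

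For (iv), let $\eta\ge2m_*^2$. Then $m\ge m_*$ on every torus. Given $p\in\R^d$, we choose lattice momenta that converge to $p$ and pass to the limit in Lemma \ref{weak}(c). This gives the first inequality. On the torus, $\Tree(0,x,y)-U(0,x,y)$ is nonnegative and has integral $2\chi^3\theta\le Cm^{-3-3\alpha}$. The measure $\Tree(0,x,y)\,dx\,dy$ is twice the image of $G\otimes G\otimes G$ under $(v,v',v'')\mapsto(v+v',v+v'')$. By tightness it converges weakly to the same expression formed from $U_2^\eta$. This gives the second inequality.
\end{proof}

\section{Conclusions}

Although the weight \eqref{field} is complex, its correlations are governed by a positive measure on self-repelling paths. This gave us a real vacuum energy and a real gap for any number of ferromagnetically coupled cubic oscillators. It also gave non-Gaussian continuum limits in dimensions two to five at all couplings. The condition $d<6$ enters the estimates through \eqref{free}, which expresses the finiteness of the triangle diagram at short distances.

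Three questions remain. The first is whether the limit in Theorem \ref{main} is independent of the subsequence and invariant under rotations. The second is to reconstruct a Hamiltonian from the limiting correlations and to carry Theorem \ref{spectrum} over to it. The third concerns the edge $\eta\to0$. There \eqref{chibound} shows that the susceptibility diverges, and for $d=2$ one expects the conformal field theory identified by Cardy \cite{C}.

\end{document}
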